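\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm0}{Theorem}
\newtheorem{cor0}[thm0]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathfrak{d}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\alb}{alb}
\DeclareMathOperator{\re}{Re}

\title[Large depth and orbifold pencils]{Characters of large depth and
orbifold pencils on the projective plane}
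\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $C$ be a reduced plane curve with arbitrary singularities, and let
$\zeta\ne1$ be a root of its Alexander polynomial of order
$N\ne3,4,6,10$. We prove that if $\zeta$ has multiplicity at least $39$,
then all the corresponding cohomology comes from a single orbifold pencil,
so the associated Albanese map has one-dimensional image. For $N\ge2560$
multiplicity $4$ suffices, and this is optimal. The proof shows that a
counterexample would give solutions of the Euler--Poisson--Darboux equation
with algebraic differentials, and that there are too few of these.
\end{abstract}

\maketitle

\section*{Introduction}

A pencil of plane curves leaves a trace on the fundamental group of the
complement to any curve made up of its special members. Let $C=\{F=0\}$ be a
reduced curve of degree $d$ and put $X_C=\PP^2\setminus C$. For a root of
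unity $\zeta$ whose order $N\ge2$ divides $d$, let $\chi$ be the character
of $\pi_1(X_C)$ sending every meridian to $\zeta$. If $C$ is irreducible,
all non-trivial characters are of this kind. The \emph{depth}
$$r=\dim H^1(X_C,\chi)$$
is the multiplicity of $\zeta$ as a root of the Alexander polynomial of
$C$. Pencils produce arbitrarily large depth: if $C$ is a union of $n$
general members of a pencil and $N$ divides $n$, then $r\ge n-2$. We ask
whether large depth can arise in any other way.

Characters on positive-dimensional components of the characteristic
varieties come from orbifold pencils \cite{Ara,ACM}, but isolated ones need
not \cite[\S3]{ACL}. The usual approach to these goes through a smooth
projective model $V$ of the cyclic cover defined by $\chi$. Write
$\alb_\chi$ for the Albanese map of $V$ followed by the projection onto the
isogeny factor on which $\mu_N$ acts by primitive characters. For covers of
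small degree this map was studied by de Franchis and Comessatti
(cf.~\cite{CC}), and Kulikov \cite{Kul} studied the curves of Albanese
dimension one. Pencils of elliptic type are constructed in \cite{CL}, and
pencils for certain characters of order two in \cite{ACL2}.

The closest earlier result is the main theorem of Artal Bartolo,
Cogolludo-Agust\'{\i}n and Libgober \cite[Theorem 4]{ACL}. It produces an
orbifold pencil under two assumptions. First, a suitable factor of the local
Albanese variety of a singular point must be the Jacobian of a quotient of
an exceptional curve. Second, the image of $V$ in this Jacobian must be a
curve. Here we replace both assumptions by a lower bound on the depth which
depends neither on the degree nor on the singularities of $C$. That the
Albanese image is a curve becomes part of the conclusion.

\begin{thm0}\label{main}
Let $C$ be a reduced plane curve with arbitrary singularities, and let
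$\chi$, $N$, $r$ be as above. Assume that $N\notin\{3,4,6,10\}$ and that
$$
r\ \ge\ \begin{cases}39&\text{if } N<92,\\ 6&\text{if } 92\le N<2560,\\
4&\text{if } N\ge2560.\end{cases}
$$
Then there is a $\mu_N$-equivariant morphism $V\to D$ onto a curve, with
connected fibers, which induces an isomorphism on the eigenspaces of $H^1$
for all primitive characters of $\mu_N$.

In particular, the image of $\alb_\chi$ is a curve, and $C$ belongs to a
global quotient orbifold pencil $X_C\to D/\mu_N$ whose target has exactly
$r+2$ orbifold points. The character $\chi$ and the whole of $H^1(X_C,\chi)$
are pulled back from this target.
\end{thm0}

The bound $4$ cannot be lowered for any $N\ge2560$
(Theorem~\ref{sharp}). For $N=3,4,6$ the existence of some orbifold pencil
is classical, so we obtain the following.

\begin{cor0}\label{exist}
If $N\ne10$ and $r\ge39$, then $\chi$ is pulled back by a global quotient
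orbifold pencil containing $C$.
\end{cor0}

For irreducible curves with only nodes and cusps, bounds on the Alexander
polynomial which are linear in $d$ are given in \cite{CL,Klo}. For line
arrangements, the orders of its roots are bounded in \cite{XYZ}.
Theorem~\ref{main} gives a bound valid for all singularities.

\begin{cor0}\label{irr}
A root of the Alexander polynomial of an irreducible plane curve has
multiplicity at most $38$, unless its order is $6$ or $10$.
\end{cor0}

One would like to have Theorem~\ref{main} for every order, and for all the
characters allowed in \cite{ACL}, which may take different values on
different components of $C$. We do not prove this; Remark~\ref{limits} says
where the method stops. The constants $39$, $6$, $92$ and $2560$ are not
claimed to be optimal.

The proof occupies Section~\ref{proofs}. Suppose that the Albanese image is
a surface. Inequalities of Pl\"ucker type show that the abelian integrals of
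$V$ satisfy a second order linear equation whose symbol has small degree. A
count of zeros and poles then identifies it with the Euler--Poisson--Darboux
equation. The integrals can therefore be expanded in hypergeometric
functions, and algebraicity leaves too few possible exponents. Osculating
spaces and Laplace equations are classical tools \cite{Dar,GH}. The use of
Kimura's theorem along an invariant curve is borrowed from the
non-integrability theory of Morales-Ruiz and Ramis \cite{MR}.
Section~\ref{examples} contains the examples.

\numberwithin{equation}{section}

\section{Preliminaries}

\subsection{Orders along curves}
Let $\KK$ be a finite extension of $\CC(\PP^2)$ and let $E\subset\PP^2$ be
an irreducible curve. Near a general point of $E$ we use coordinates $(z,w)$
with $E=\{z=0\}$. Each of the $[\KK:\CC(\PP^2)]$ branches of $\KK$ expands
its elements in Puiseux series in $z$. For a section $s$ of a vector bundle
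with coefficients in $\KK$, let $\ord s$ be the least exponent of $z$
occurring in a holomorphic frame. We call $s$ \emph{primitive} along $E$ if
$\ord s=0$.

If $\phi$ is a number depending on $E$ and on the branch, then $\deg\phi$
denotes the sum over $E$ of $\deg E$ times the mean of $\phi$ over the
branches. For instance $\deg\one_C=d$, where $\one_C$ is $1$ for $E\subset C$
and $0$ otherwise. Taking norms gives, for $s\ne0$,
\begin{equation}\label{product}
\deg(\ord s)\le m\quad\text{if $s$ is a section of }
\Oc(m)^{\oplus n}\otimes\KK,
\end{equation}
with equality if $n=1$. We write $T$ for the tangent bundle of $\PP^2$.

\subsection{Cyclic covers}
We take for $V$ a smooth equivariant compactification of the unramified
cover of $X_C$ defined by $\chi$, mapping to $\PP^2$. The eigenspaces of
$H^1(V,\CC)$ for the primitive characters of $\mu_N$ are Galois conjugate.
They are identified with the groups $H^1(X_C,\chi^a)$, $(a,N)=1$, and have
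dimension $r$ (cf.~\cite{Lib,ACL2}).

For $0<a<N$, let $W_a$ be the space of holomorphic $1$-forms on $V$ which
transform like $F^{a/N}$. Thus $r=\dim W_a+\dim W_{N-a}$ if $(a,N)=1$.
Holomorphic forms are closed, so near a general point of a component of $C$
every $\omega\in W_a$ can be written as
\begin{equation}\label{localform}
\omega=d(z^{a/N}f),\qquad f\text{ holomorphic in }(z,w).
\end{equation}
Hence the elements of $W_a\wedge W_b$ have order at least $(a+b)/N-1$ along
$C$. By \eqref{product},
\begin{equation}\label{wedge}
W_a\wedge W_b=0\quad\text{if } a+b\ge N.
\end{equation}
This is the classical argument of de Franchis and Comessatti
(cf.~\cite{CC}). If $\eps=1-2a/N>0$, the same estimate shows that the
elements of $W_a\wedge W_a$ have the form
\begin{equation}\label{plucker}
F^{-\eps}p\,\Omega,\qquad p\text{ a homogeneous polynomial of degree }
\eps d-3,
\end{equation}
where $\Omega$ generates $\Omega^2_{\PP^2}(3)$.

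\subsection{Orbifold pencils}\label{pencils}
Let $\mu_N$ act faithfully on a curve $D$, and let $V\to D$ be an
equivariant surjective morphism. Then $D/\mu_N\cong\PP^1$, and the induced
map $X_C\to D/\mu_N$ is a global quotient orbifold pencil in the sense of
\cite[\S1.3]{ACL}. It pulls back the character of the cover $D\to D/\mu_N$
to $\chi$. If this cover has $n$ branch points, each primitive eigenspace of
$H^1(D)$ has dimension $n-2$. The curve of $V$ dominating a component of $C$
is fixed pointwise by $\mu_N$. Hence $C$ lies in the union of the $n$
corresponding members of the pencil.

Call a space of $1$-forms \emph{proportional} if all wedge products of its
elements vanish. By the Castelnuovo--de Franchis theorem \cite[IV.5]{BHPV},
a proportional space of holomorphic forms of dimension at least $2$ is
pulled back by a unique fibration $V\to D$ with connected fibers. If the
space is spanned by eigenforms with primitive characters, then this
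fibration is equivariant and the action on $D$ is faithful.

\subsection{Hypergeometric equations}
We use the following part of Kimura's theorem \cite{Kim}. Suppose that a
hypergeometric equation with exponent differences
$\lambda_1,\lambda_2,\lambda_3\in\CC$ has a non-zero solution with algebraic
logarithmic derivative. Then one of $\lambda_1\pm\lambda_2\pm\lambda_3$ is
an odd integer, or two of the $\lambda_i$ lie in $\frac12+\ZZ$, or all three
are rational with denominators at most $5$.

\begin{lem}\label{beta}
If $p,q$ are rational and $p,q,p+q\notin\ZZ$, then the function
$\int t^{p-1}(1-t)^{q-1}dt$ is transcendental.
\end{lem}

\begin{proof}
Otherwise, taking a trace, we get a primitive $t^p(1-t)^q\phi$ with
$\phi\in\CC(t)$. Then $t(1-t)\phi'+(p-(p+q)t)\phi=1$. Polar parts show that
$\phi$ is a polynomial. The left side then has degree $\deg\phi+1$, which is
absurd.
\end{proof}

Let $\alpha$ be rational with $\frac5{14}\le\alpha<\frac12$, and put
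$\eps=1-2\alpha$. The \emph{Euler--Poisson--Darboux equation} is
\begin{equation}\label{EPD}
(X-Y)u_{XY}=\alpha(u_X-u_Y).
\end{equation}
With $t=Y/X$, the function $X^\beta g(t)$ solves it if and only if
\begin{equation}\label{HG}
t(1-t)g''+\bigl(1-\alpha-\beta-(1+\alpha-\beta)t\bigr)g'+\alpha\beta g=0.
\end{equation}
Besides the constants, \eqref{EPD} has the homogeneous solutions
$$
\Phi=\int t^{\alpha-1}(1-t)^{\eps-1}dt,\quad
U_\pm=(\sqrt X\pm\sqrt Y)^\eps,\quad U_+U_-=(X-Y)^\eps,
$$
of degrees $0$, $\eps/2$ and $\eps$. Note that $d\Phi$ is a holomorphic
differential on a compact Riemann surface covering the $t$-line.

\begin{lem}\label{kimura}
Let $g\ne0$ solve \eqref{HG}, with $g'/g$ algebraic. Then
$\beta\in\{0,\eps/2,\eps\}+\ZZ$. If $0<\beta<1$, then $X^\beta g$ is a
linear combination of $U_+$, $U_-$ and $U_+U_-$.
\end{lem}

\begin{proof}
Kummer's quadratic transformation $t\mapsto4t/(1+t)^2$ reduces \eqref{HG} to
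an equation with exponent differences $\frac12$, $\frac\eps2$,
$\alpha+\beta$. As $0<\eps/2\le1/7$, Kimura's theorem gives
$\alpha+\beta\equiv\pm\alpha$ or $\frac12$ modulo $\ZZ$. This is the first
assertion. For $\beta=\eps/2$, the functions $U_\pm$ give a basis of
solutions. For $\beta=\eps$ we have
$$g=(1-t)^\eps\Bigl(c_1+c_2\int t^{-\alpha}(1-t)^{-\eps-1}dt\Bigr),$$
and $c_2=0$ by Lemma~\ref{beta}.
\end{proof}

\section{Proof of Theorem \ref{main} and Corollaries \ref{exist} and
\ref{irr}}\label{proofs}

\subsection{A first reduction}\label{reduction}
By \S\ref{pencils} and Galois conjugation, it suffices to find one $a$ prime
to $N$ for which $W_a+W_{N-a}$ is proportional. For $N=2$ this follows from
\eqref{wedge}. Otherwise let $a$ be the largest integer prime to $N$ below
$N/2$, and put
$$\alpha=a/N,\qquad\eps=1-2\alpha.$$
Then $\eps$ is $1/N$, $2/N$ or $4/N$, according as $N$ is odd, divisible by
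$4$, or congruent to $2$ modulo $4$. Since $N\notin\{3,4,6,10\}$, we have
$\eps\le2/7$ and $\alpha\ge5/14$. Moreover $\alpha\ge2/5$ unless
$N\in\{8,14,18\}$.

We assume that $W_a+W_{N-a}$ is not proportional, and derive a
contradiction. By \eqref{wedge}, this means that $W_{N-a}=0$ and that $W_a$
is a non-proportional space of dimension $r$.

\begin{lem}\label{small}
A proportional subspace of $W_a$ has dimension at most $2$, and at most $1$
if $\eps\le1/4$.
\end{lem}

\begin{proof}
A proportional subspace of dimension at least $2$ defines a fibration
$V\to D$. Let $f/g$ be the resulting pencil of plane curves, with $f,g$
coprime of degree $b$, and let $n$ be the number of branch points. Then
$d\le nb$. As $W_{N-a}=0$, the forms of $W_a$ coming from $D$ have a basis
$(f/g)^j\omega$, $0\le j\le n-3$. Choose $\omega'\in W_a$ with
$\omega\wedge\omega'\ne0$. The polynomial \eqref{plucker} of
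$\omega\wedge\omega'$ is divisible by $g^{n-3}$. So
$(n-3)b<\eps d\le\eps nb$, that is, $n<3/(1-\eps)$.
\end{proof}

\subsection{Osculating spaces}
Let $W\subset W_a$ be a non-proportional subspace. Integrating its forms
gives a multivalued function $\bu$ with values in $W^*$. The derivatives of
$\bu$ of orders $1,\dots,k$ are $F^\alpha$ times rational vectors. They
therefore span a saturated subsheaf $O_k\subset W^*\otimes\Oc$. Put $O_0=0$
and let $g_k$ be the rank of $O_k/O_{k-1}$. Then $g_1=2$ and
$\sum g_k=\dim W$.

Differentiation of $\bu$ gives maps $\Sym^kT\to(O_k/O_{k-1})\otimes\KK$,
where $\KK=\CC(V)$. Let $I_k$ be their kernels, and put $Q_k=\Sym^kT/I_k$.
At the generic point, $\bigoplus I_k$ is a homogeneous ideal in two
variables with Hilbert function $g_k$. We recall two standard facts
(cf.~\cite{Iar}). If $I_k\ne0$, then $g_{k+1}\le g_k$. If $g_{k+1}=g_k$, then
$I_k$ and $I_{k+1}$ consist of all multiples of a single form of degree
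$g_k$.

For $g_k>0$, let $\rho_k$ be the order along $E$ of the determinant of
$Q_k\to(O_k/O_{k-1})\otimes\KK$, and define the integer
$$R_k=\rho_k-(g_k\alpha-1)\one_C.$$

\begin{lem}\label{basic}
If $g_k>0$, then $R_k\ge0$, $\deg Q_k>0$, and
\begin{equation}\label{budget0}
\sum_{j\le k}(\deg R_j+\deg Q_j)\le\Bigl(k-\alpha\sum_{j\le k}g_j\Bigr)d.
\end{equation}
\end{lem}

\begin{proof}
Off $C$ the function $\bu$ is holomorphic. Along $C$, modulo $O_{k-1}$, we
have for $j+l=k$ and $l\ge1$
$$
\partial_z^j\partial_w^l\bu\equiv
z^\alpha\partial_z^j(z^{-\alpha}\partial_w^l\bu),\qquad
\partial_z^k\bu\equiv
z^{\alpha-1}\partial_z^{k-1}(z^{1-\alpha}\partial_z\bu).
$$
By \eqref{localform} the right sides have orders at least $\alpha$ and
$\alpha-1$. Hence $R_k\ge0$. Next, $\deg Q_k>0$ because $T$ is ample.
Finally $\sum_{j\le k}(\deg\rho_j+\deg Q_j)=\deg O_k\le0$.
\end{proof}

\begin{lem}\label{tail}
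At most two of the $g_k$ equal $1$, and at most one does if $\eps\le1/4$.
\end{lem}

\begin{proof}
Suppose that $m\ge2$ of them equal $1$, the first being $g_k$. Then
$I_k=v\cdot\Sym^{k-1}T$ for a rational vector field $v$. So $O_{k-1}$ is
constant along the leaves of $v$. Its annihilator at a general point is an
$m$-dimensional space of forms vanishing at every point of the leaf. Thus
the general leaf is algebraic.

The space of forms in $W$ which restrict to zero on a curve in $V$ depends
only on the abelian subvariety of $\Alb(V)$ generated by that curve. There
are countably many such subvarieties. Hence one subspace of dimension at
least $m$ restricts to zero on infinitely many leaves, and so kills $v$.
This subspace is proportional, and Lemma~\ref{small} applies.
\end{proof}

Suppose now that $g_{k_0}=\dots=g_{k_1}=2$ with $k_0<k_1$. In this range,
$I_k$ consists of the multiples of a quadratic form. We represent it by a
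section $\sigma$ of $\Sym^2T(\ell)$ with finitely many zeros. By the Euler
sequence, $\delta:=\ell+3>0$. In codimension one, $Q_k$ is the cokernel of
$\Sym^{k-2}T(-\ell)\to\Sym^kT$, so
\begin{equation}\label{degQ}
\deg Q_k=3+(k-1)(\delta+3).
\end{equation}
Let $C'$ be the union of the components of $C$ along which the coefficient
of $\partial_z^2$ in $\sigma$ does not vanish, and put $d'=\deg C'$.

\begin{lem}\label{growth}
For $k_0\le k<k_1$ we have $R_{k+1}\ge R_k+\one_{C'}$.
\end{lem}

\begin{proof}
Let $v$ be a local holomorphic vector field such that $v|_E\ne0$ does not
divide $\sigma|_E$. Multiplication by $v$ is an isomorphism
$Q_k\to Q_{k+1}$ at a general point of $E$. So $R_{k+1}-R_k$ is the order of
the determinant of the $\Oc$-linear map
$v\colon O_k/O_{k-1}\to O_{k+1}/O_k$, and is non-negative.

For $E\subset C'$ we may take $v=\partial_w$, and we must show that this map
is not injective on $E$. Choose the primitive $\bu=z^\alpha\mathbf f$ given
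by \eqref{localform}. It is not a section of $O_{k-1}$. Otherwise, by
analytic continuation, $O_{k-1}$ would contain all periods, and these span
$W^*$. So we can write $\mathbf f=\mathbf o+z^m\mathbf g$ with $m\ge0$,
$\mathbf o\in O_{k-1}$ and $\mathbf g|_E\notin O_{k-1}|_E$. Since
$\partial_w\mathbf f$ and $\alpha\mathbf f+z\partial_z\mathbf f$ lie in
$O_1$, both $\partial_w\mathbf g$ and
$\mathbf g_1=(\alpha+m)\mathbf g+z\partial_z\mathbf g$ lie in $O_k$. Thus
$\mathbf g_1|_E$ is non-zero modulo $O_{k-1}$, while
$\partial_w\mathbf g_1|_E\in O_k|_E$.
\end{proof}

Put $K=19,3,2$ in the three respective cases of Theorem~\ref{main}. In each
case
\begin{equation}\label{Kchoice}
(K-1)\alpha\ge22\eps.
\end{equation}

\begin{prop}
For $W=W_a$ we have $g_1=\dots=g_K=2$.
\end{prop}

\begin{proof}
By Lemma~\ref{tail} and the assumption on $r$, it is enough to exclude
$g_2=3$. If $\alpha\ge2/5$, this follows from \eqref{budget0} with $k=2$.
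Otherwise $r\ge39$. Suppose that $g_2=3$. Then \eqref{budget0} with $k=3$
and $k=5$ gives $g_4\le g_3\le3$ and $g_5\le2$. By Lemma~\ref{tail},
$g_5=\dots=g_{17}=2$. Take $\sigma$ for this range. By \eqref{budget0},
\eqref{degQ} and Lemma~\ref{growth},
$$78(\delta+d')=\sum_{j=5}^{17}(j-5)(\delta+d')\le17\eps d,$$
so $\delta+d'<d/14$.

As $g_2=3$, the expression $(\bu_z\wedge\bu_w\wedge\sigma\bu)\,dz\wedge dw$
is a non-zero section of $\bigwedge^3W^*\otimes\Oc(\ell-3)\otimes\KK$. By the
proof of Lemma~\ref{basic}, its order is at least
$(3\alpha-1)\one_C-\one_{C'}$. Now \eqref{product} gives
$d/14-d'\le\ell-3<\delta$, a contradiction.
\end{proof}

From now on $W$ is a general subspace of $W_a$ of dimension $2K$. It still
has $g_1=\dots=g_K=2$, and $\sigma$, $\delta$, $C'$ refer to this range. Put
$R=R_1+\dots+R_K$. The preceding lemmas give
\begin{gather}
\deg R+\tbinom K2\delta<K\eps d,\label{budget}\\
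R\ge(K-1)R_2+\tbinom{K-1}2\one_{C'},\qquad R_2\ge\one_{C'}.\label{RR}
\end{gather}
For $K=2,3,19$, \eqref{RR} implies $\binom K2(R_2+4\cdot\one_{C'})\le11R$.
Together with \eqref{budget} and \eqref{Kchoice}, this yields
\begin{equation}\label{key}
\deg R_2+4d'+11\delta<\alpha d.
\end{equation}

\subsection{The Euler--Poisson--Darboux equation}
Enlarge $\KK$ by a square root of the discriminant of $\sigma$, and number
the two linear factors of $\sigma$. Along $E$, let $v_1,v_2$ be primitive
vector fields in these directions. Write
$$v_i\bu=z^{o_i}\xi_i,\qquad\xi_i\text{ primitive}.$$
Then $o_i\ge0$ off $C$, and $o_i\ge\alpha-1+\min(1,\ord v_i(z))$ on $C$.

If $\tilde v_1,\tilde v_2$ are vector fields over $\KK$ in the two
directions, then $\deg(\ord\tilde v_1)+\deg(\ord\tilde v_2)=-\ell$. Each
term is at most $2$, as $T$ is a subbundle of $\Oc(2)^{\oplus3}$. Applying
\eqref{product} to $\tilde v_i\bu$, we obtain
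\begin{equation}\label{dego}
\deg o_i\le\ell+2<\delta.
\end{equation}
If the two directions coincided, we would have
$o_1\ge\alpha\one_C-\one_{C'}$, contrary to \eqref{key} and \eqref{dego}. So
the discriminant, which has degree $2\ell+6$, is not zero. Put
$\tau=\ord(v_1\wedge v_2)\in\frac12\NN$. Then $\deg\tau=\delta$.

Near a general point choose coordinates with $v_1\parallel\partial_x$ and
$v_2\parallel\partial_y$. Since $\sigma\in I_2$, there is a unique equation
$$\bu_{xy}=A\bu_x+B\bu_y.$$
The forms $\gamma_1=B\,dx$ and $\gamma_2=A\,dy$ do not depend on the choice
of $x,y$, and they are defined over $\KK$.

\begin{prop}\label{structure}
The forms $\gamma_1,\gamma_2$ are non-zero, and
$$\alpha\,d\gamma_2=\gamma_1\wedge\gamma_2=-\alpha\,d\gamma_1.$$
\end{prop}

\begin{proof}
Put $\Psi=\alpha\,d\gamma_2-\gamma_1\wedge\gamma_2$. We claim that along
every $E$, and on every branch,
\begin{equation}\label{claim}
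\ord\Psi+o_1\ge\alpha\one_C-R_2-4\cdot\one_{C'}-10\tau.
\end{equation}
If $\Psi\ne0$, then $\deg(\ord\Psi)=-3$, and \eqref{claim} contradicts
\eqref{key} and \eqref{dego}. So the claim gives the first equality, and the
second follows by symmetry.

Let $\Gamma=\ord(\xi_1\wedge\xi_2)$. The differential equation shows that
$$v_2\xi_1=p_1\xi_1+p\,\xi_2,\qquad v_1\xi_2=q\,\xi_1+q_2\xi_2.$$
The four coefficients have order at least $-\Gamma$ if $\tau=0$. If
$\tau>0$, half-integral exponents may occur, and the bound is
$-\Gamma-\frac12$. Writing $[v_1,v_2]=c_1v_1+c_2v_2$, we have
\begin{equation}\label{gammas}
\gamma_1(v_1)=pz^{o_1-o_2},\qquad
\gamma_2(v_2)=qz^{o_2-o_1}=o_1\frac{v_2(z)}z+p_1+c_1.
\end{equation}
Next, write $\xi_1=\phi\xi_2+z^\Gamma\xi'$ with $\ord\xi'\ge0$. Modulo $O_1$
we get $v_1^2\bu\equiv z^{o_1+\Gamma}v_1\xi'$. This class has order at least
$o_1+\Gamma$, since differentiation $T\otimes O_1\to O_2/O_1$ is
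$\Oc$-linear. The same applies to $v_2^2\bu$. As $v_1^2\wedge v_2^2$ has
order $3\tau$ in $\det Q_2$, we find
\begin{equation}\label{R2}
R_2+(2\alpha-1)\one_C=\rho_2\ge o_1+o_2+2\Gamma-3\tau.
\end{equation}

\emph{Case 1: $\tau>0$ or $E\subset C'$.} Here
$\ord c_1\ge-\tau-\frac12$ and $\ord\gamma_2=\ord\gamma_2(v_2)-\tau$. Also
$$(\gamma_1\wedge\gamma_2)(v_1,v_2)=pq.$$
By \eqref{gammas}, both $d\gamma_2$ and $\gamma_1\wedge\gamma_2$ have order
at least $-2\Gamma-2\tau-2$. So \eqref{R2} gives
$$\ord\Psi+o_1\ge2o_1+o_2-\rho_2-5\tau-2.$$
If $E\not\subset C$, the right side is at least $-R_2-9\tau$. If
$E\subset C'$, it is at least $\alpha-R_2-4-5\tau$. In the remaining case
$v_1$ and $v_2$ are both tangent to $E$. Then $o_i\ge\alpha-\frac12$, and the
right side is at least $\alpha-R_2-\frac52-5\tau\ge\alpha-R_2-10\tau$.

In the other cases $\tau=0$. We may then take $v_1=\partial_x$ and
$v_2=\partial_y$ for holomorphic coordinates $x,y$ at a general point of $E$.
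We have $\Psi=(\alpha A_x-AB)\,dx\wedge dy$, and $AB=pq$ has order at least
$-2\Gamma$.

\emph{Case 2: $E\not\subset C$.} If $o_1=\Gamma=0$, then $A$ is regular.
Otherwise $\ord A_x\ge-1-\max(1,\Gamma)$. Either way
$\ord\Psi\ge-2o_1-2\Gamma$, and \eqref{claim} follows from \eqref{R2}.

\emph{Case 3: $E=\{y=0\}\subset C$.} Take $z=y$. Then $o_1\ge\alpha$ and
$A=p_1$, so $\ord\Psi\ge-2\Gamma\ge-R_2$.

\emph{Case 4: $E=\{x=0\}\subset C$.} Take $z=x$. Then $o_1\ge\alpha-1$,
$o_2\ge\alpha$, $A=qx^{o_2-o_1}$ and $B=o_2/x+q_2$. Hence
$$
x^{o_1}(\alpha A_x-AB)=
x^{o_2-1}\Bigl(\bigl(\alpha(o_2-o_1)-o_2\bigr)q+x(\alpha q_x-qq_2)\Bigr).
$$
If $R_2\ge1$, this has order at least
$\alpha-\max(1+\Gamma,2\Gamma)\ge\alpha-R_2$. If $R_2=0$, then \eqref{R2}
forces $\Gamma=0$, $o_1=\alpha-1$ and $o_2=\alpha$. The first term in the
bracket then vanishes, and the order is at least $\alpha$. This proves
\eqref{claim}.

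Finally, suppose that $\gamma_1=0$. Then Case 4 cannot occur with $R_2=0$,
because there $B$ has a pole. It follows that
$o_1\ge\alpha\one_C-R_2-2\tau$ everywhere, contrary to \eqref{key} and
\eqref{dego}. By symmetry $\gamma_2\ne0$ as well.
\end{proof}

Put
$$
\varpi_1=-\gamma_1/\alpha,\quad\varpi_2=\gamma_2/\alpha,\quad
\vartheta=\varpi_1-\varpi_2,\quad h=\varpi_1\wedge\varpi_2.
$$
Then $\vartheta$ is a closed rational $1$-form on $\PP^2$, and
$d\varpi_i=-\vartheta\wedge\varpi_i$. So near a general point there are
functions $X,Y$ with $\varpi_1=dX/(X-Y)$ and $\varpi_2=dY/(X-Y)$, and $\bu$
satisfies \eqref{EPD}. Let $D_1,D_2$ be the vector fields over $\KK$ dual to
$\varpi_1,\varpi_2$. In terms of them,
\begin{equation}\label{EPDD}
[D_1,D_2]=D_1+D_2,\qquad D_2D_1\bu=(\alpha-1)D_1\bu-\alpha D_2\bu.
\end{equation}

Let $e\in\CC$ be the residue of $\vartheta$ along $E$. Call $E$
\emph{ordinary} if $R_2=\tau=0$. By Cases 2 and 4 and symmetry, $e=-\one_C$
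along ordinary curves. The residue theorem on a general line gives
$\deg e=0$, and therefore
\begin{equation}\label{residue}
d\le\sum_{E\text{ not ordinary}}(\re e+1)\deg E.
\end{equation}

\subsection{Bounding the residues}
If $K=2$, the polynomials \eqref{plucker} coming from $W\wedge W$ form a
space of dimension at most $6$. Let $\mathcal S$ be the span of all
$$(p\,dp'-p'\,dp)\wedge(p''\,dp'''-p'''\,dp'')/\Omega$$
with $p,p',p'',p'''$ in this space. It consists of homogeneous polynomials
of one degree, less than $4\eps d$, and
$\dim\mathcal S\le\binom{15}2=105$.

\begin{prop}\label{local}
Along each irreducible curve $E$, one of the following holds:
\begin{enumerate}
\item $\re e\le\tau+1$;
\item $\re e+1\le\tau+(R+K^2\tau)/\max(1,2K-4)$;
\item $K=2$, $\tau\ge1$, and $\re e+1\le\ord\Xi+6\tau$ for some non-zero
$\Xi\in\mathcal S$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix a branch. Let $\mu\ge0$ be the least number such that $z^\mu\varpi_1$
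has coefficients of non-negative order in the frame $dz/z$, $dw$. Suppose
that $\vartheta$ has at most a simple pole. If $\mu>1$, then
$\ord\varpi_2=\ord\varpi_1\le-\mu$, and so
$$\tau=\ord(\vartheta\wedge\varpi_1)-2\ord\varpi_1\ge\mu-1.$$
Thus (1) holds whenever $\re e\le\mu$. Two cases remain:
\begin{itemize}
\item[(R)] $\vartheta$ has a simple pole and $\re e>\mu$;
\item[(I)] $\vartheta$ has a multiple pole.
\end{itemize}
We shall show that (I) is impossible, and that (R) implies (2) or (3).

We work in $\mathcal R=\CC[[w]]((z^{1/2N}))$. The series constructed in Step
1 have coefficients holomorphic on a common disc. Moving the base point
along $E$, we may thus assume that any finitely many non-zero ones are units
of $\mathcal R$. Let $\widehat W\subset\mathcal R$ be the space of all
primitives of forms in $W$. It has dimension $2K+1\ge5$.

\smallskip
\emph{Step 1: separation of variables.} Multiplying $z$ by a unit, we may
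assume that $\vartheta=\varphi(z)\,dz/z$. Here $\varphi=e$ in case (R), and
$\varphi=e-lz^{-l}$ with $l>0$ in case (I). The equation
$(z\partial_z+\varphi)f_1=\varpi_1(z\partial_z)$ can be solved term by term.
Its solution is unique, if in case (R) we require $\ord f_1\ge-\mu$. As
$d\varpi_1=-\vartheta\wedge\varpi_1$, the series
$\partial_wf_1-\varpi_1(\partial_w)$ solves the homogeneous equation, and so
vanishes. With $f_2=f_1-1$ we get
$$\varpi_i=df_i+f_i\vartheta,\qquad\varpi_i(\partial_z)\ne0.$$
Exchanging the two directions if necessary, assume $\ord f_1\le\ord f_2$. In
case (R) we have $\ord f_1=-\mu$ and $\ord\varpi_i=\ord f_i-1$.

Put $t=f_2/f_1$, so that $f_1=1/(1-t)$. The closed form
$\varpi_1/f_1=\vartheta+d\log f_1$ has residue $e'=e+\ord f_1$. In case (R),
$e'=e-\mu$ has positive real part. Change $z$ once more, so that
$\varpi_1/f_1=\varphi\,dz/z$ with $e'$ in place of $e$ in $\varphi$. Since
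$\varpi_2=t\varpi_1+f_1dt$, we have
\begin{equation}\label{h}
h=f_1^2\,\varphi\,\frac{dz}z\wedge dt.
\end{equation}
So we may use $z,t$ as independent variables. With
$\theta=\varphi^{-1}z\partial_z$ we get
$$D_1=(1-t)(\theta-t\partial_t),\qquad D_2=(1-t)\partial_t,$$
and \eqref{EPDD} becomes
\begin{equation}\label{sep}
(1-t)\,\partial_t(\theta-t\partial_t)u=
\alpha\bigl(\theta-(1+t)\partial_t\bigr)u\qquad(u\in\widehat W).
\end{equation}
This is \eqref{HG} with $\theta$ in place of $\beta$.

\smallskip
\emph{Step 2: expansion by weights.} Let $t_0$ be the value of $t$ at the
base point. Put $y=t-t_0$ and $\Lambda=\log z$. We show that each
$u\in\widehat W$ has a formal expansion
\begin{equation}\label{expansion}
u=\sum_iz^iG_i,\qquad G_i\in\CC[[y]][y^\CC,\log y,\Lambda],
\end{equation}
in which every left half-plane contains only finitely many of the
\emph{weights} $i\in\CC$. If $t$ is not constant on $E$, we may assume that
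$t_0\ne0,1$ and that $(z,y)$ are formal coordinates. Then
\eqref{expansion} is immediate, and we put $k=0$.

Otherwise $y=cz^k\exp\eta$, where $c\in\CC^*$, $k>0$, and $\eta$ lies in the
maximal ideal of $\CC[[w,z^{1/2N}]]$. After multiplication by a constant and
a power of $y$, equation \eqref{sep} reads
$$\bigl(y\partial_y(y\partial_y-\nu_0)+yL\bigr)u=0.$$
Here $L$ is a polynomial in $y$, $\theta$, $y\partial_y$, and $\nu_0$ equals
$\theta+\alpha$, $\eps$ or $1$ according as $t_0=0$, $t_0=1$ or $t_0\ne0,1$.

We look for a solution $\sum_jz^j\phi_j(\eta)$, $j\in\frac1{2N}\NN$, with the
same Cauchy data as $u$ on $w=0$. On the $j$-th term, $y\partial_y$ acts as
$\partial_\eta$ and $z\partial_z$ acts as $j-k\partial_\eta$. Thus $\phi_j$
must satisfy a second order equation with constant coefficients and leading
coefficient $1$ or $1+k/e'\ne0$. Its right side, and the values $\phi_j(0)$
and $\phi_j'(0)$, are determined by the earlier terms and the Cauchy data.
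So a solution exists, and each $\phi_j$ is a finite combination of functions
$\eta^m\exp(\nu\eta)$. The curve $w=0$ is not characteristic, because
$\varpi_i(\partial_z)\ne0$. Hence this solution equals $u$.

Give $z^j\eta^m\exp(\nu\eta)$ the weight $j-k\nu$. Multiplication by $y$
preserves weights. The operator $\theta$ preserves them in case (R), and
raises them by positive multiples of $l$ in case (I). Any other weight comes
from a characteristic root $\nu$ of the equation for some $\phi_j$. It then
equals $j-k\nu$ with $\nu\in\{0,1,\eps,\alpha\}$, or, in case (R) with
$t_0=0$, it equals $(j-k\alpha)/(1+k/e')$. The real parts of these numbers
tend to $+\infty$ with $j$. So only finitely many characteristic roots
contribute to the weights in a given left half-plane. These weights are thus
finite in number. For each of them $m$ is bounded, and $\nu$ lies in
finitely many translates of $\NN$. Substituting $\eta=\log(y/c)-k\Lambda$
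gives \eqref{expansion}.

The series with these finiteness properties form a ring, stable under
$\theta$ and $\partial_t$. It maps injectively to the ring of expansions
\eqref{expansion}. It also maps injectively to $\mathcal R$: if a series
maps to zero then so do its $\eta$-derivatives, and so all derivatives at
$0$ of its lowest coefficient $\phi_j$ vanish. Consequently the expansions
\eqref{expansion} satisfy exactly the same polynomial differential relations
as the elements of $\widehat W$.

In case (R), each $z^iG_i$ solves \eqref{sep} separately. Moreover
\begin{equation}\label{weightzero}
G_0\in\CC+\CC\Phi.
\end{equation}
For $k=0$ this is clear. For $k>0$, the lowest term in $j$ of a solution of
weight zero is a constant multiple of $1$ or of $y^{\nu_0}$, where $\nu_0$
is evaluated at $\theta=0$. Indeed, the characteristic roots concerned are
simple. These are the lowest terms of $1$ and of $\Phi-\Phi(t_0)$.

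\smallskip
\emph{Step 3: the use of algebraicity.} Order $\CC$ lexicographically, real
part first. By induction on the weight, and descending induction on the
power of $\Lambda$, all coefficients of the $G_i$ satisfy linear
differential equations over $\CC(t)$. So they lie in the union $\HH$ of an
increasing sequence of Picard--Vessiot extensions of $\CC(t)$. We may assume
that $\HH$ contains the functions of $t$ introduced in Section 1. The
expansions \eqref{expansion} lie in the Hahn field
$\mathcal L=\HH(\Lambda)((z^\CC))$. The only elements of $\mathcal L$ killed
by both $D_1$ and $D_2$ are the constants.

Let $\dd$ be either $\partial_\Lambda$ or a derivation of $\HH$ over
$\CC(t)$ which commutes with $\partial_t$. Acting on coefficients, $\dd$
defines a derivation of $\mathcal L$ commuting with $D_1$ and $D_2$. By
differential Galois theory \cite[Chapter 1]{PS}, an element of
$\HH[\Lambda]$ killed by all such $\dd$ is algebraic over $\CC(t)$. We claim
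that for each $\dd$ there is $c_\dd\in\CC$ with
\begin{equation}\label{galois}
\dd u-c_\dd\,\theta u\in\CC\quad\text{for all }u\in\widehat W.
\end{equation}

Let $\KK_W\subset\KK$ be the field generated by the iterated derivatives
under $D_1,D_2$, of order at least one, of the elements of $\widehat W$. It
embeds in $\mathcal L$ by Step 2. It has transcendence degree $2$. Otherwise
a non-zero vector field would kill $D_1\bu$ and $D_2\bu$, contrary to
$g_2=2$. So $D_1,D_2$ form a basis of its derivations, and
$\dd=b_1D_1+b_2D_2$ on $\KK_W$ for some $b_1,b_2\in\mathcal L$.

The commutators $[D_i,b_1D_1+b_2D_2]$ kill $\KK_W$, hence vanish. By
\eqref{EPDD} this says that
$$D_1b_1=D_1b_2=-b_2,\qquad D_2b_1=D_2b_2=b_1.$$
So $c_\dd=b_1-b_2$ is constant. The derivation $\theta=f_1D_1+f_2D_2$ also
commutes with $D_1$ and $D_2$. Hence on $\KK_W$
$$\dd=c_\dd\theta+b(D_1+D_2),\qquad D_1b=-b,\quad D_2b=b.$$
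It follows that $\dd u-c_\dd\theta u-b(D_1+D_2)u\in\CC$ for
$u\in\widehat W$. It remains to see that $b=0$. We have $\theta b=-b$. In
case (I) this gives $b=0$, since $\theta$ raises weights.

In case (R), put $X=z^{e'}$ and $Y=tX$. Then $b(X-Y)$ is constant, so
$b(D_1+D_2)$ is a constant multiple of $\partial_X+\partial_Y$. This
operator lowers weights by $e'$, while $\dd$ and $\theta$ preserve them.
Suppose that $b\ne0$, and let $u_*$ be the non-constant component of lowest
weight of a non-constant $u$. Then $(\partial_X+\partial_Y)u_*$ is constant.
By \eqref{EPD}, $u_*$ is a multiple of $X+Y$ or of $(X-Y)^\eps$. This forces
$\dim W\le2$, which is false. Thus \eqref{galois} holds.

\smallskip
\emph{Step 4: case \textup{(I)} is impossible.} If $u$ has lowest weight
$0$, then \eqref{sep} and \eqref{galois} give
$G_0\in\CC+\CC\Phi+\CC\Lambda$. As $\dim\widehat W\ge5$, some $u\ne0$ has
lowest weight $i\ne0$. By \eqref{galois}, $G_i$ is algebraic. It solves
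\eqref{HG} with $\beta=0$, so it is constant by Lemma~\ref{beta}. The
coefficient of $z^{i+l}$ in $\theta u$ is therefore a non-zero constant $c$.

By \eqref{galois}, every $\dd G_{i+l}$ is constant. So
$\psi=\partial_tG_{i+l}$ is algebraic. But the terms of weight $i+l$ in
\eqref{sep} give
$$(\psi/\Phi')'=-\alpha c\,t^{-\alpha}(1-t)^{2\alpha-1},$$
which contradicts Lemma~\ref{beta}.

\smallskip
\emph{Step 5: the weights in case \textup{(R)}.} Let $i=\beta e'\ne0$ be a
weight which occurs. By \eqref{galois},
$\dd G_i=c_\dd(\beta+\partial_\Lambda/e')G_i$. For $\dd=\partial_\Lambda$,
the top power of $\Lambda$ shows that $c_\dd=0$. So $G_i\in\HH$. Then $G_i$
is an eigenvector of every $\dd$, and $G_i'/G_i$ is algebraic. By
Lemma~\ref{kimura}, $\beta\in\{0,\eps/2,\eps\}+\ZZ$.

Next we show that $\beta\ge0$. The lowest weight is a valuation of $\KK_W$
which $D_1$ and $D_2$ do not decrease. The form
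$du=(D_1u)\varpi_1+(D_2u)\varpi_2$ is defined over $\KK_W$. It is regular on
a smooth projective model of $\KK_W$, because its pull-back to a model of
$\KK$ is regular. At the center of the valuation we can thus write
$du=\sum a_j\,dx_j$, with $a_j,x_j$ in the valuation ring. So $D_1u$ and
$D_2u$ have no negative weights, and neither has $u$.

By \eqref{weightzero} and Lemma~\ref{kimura}, keeping only the terms with
$\beta<1$, modulo constants, defines a linear map
$$\operatorname{tr}\colon W\longrightarrow
\CC\Phi\oplus\CC U_+\oplus\CC U_-\oplus\CC U_+U_-.$$

\smallskip
\emph{Step 6: from weights to orders.} Each $u$ is now a sum of monomials
$X^\beta y^\nu$ with rational $\beta,\nu\ge0$, and $\nu\in\NN$ if
$t_0\ne0,1$. Such a monomial has order $\beta e'+k\nu$. Some $\beta\ne0$
occurs, so $e'$ is a positive rational number. The operator $D_2$ lowers
$\nu$ by at most one when $t_0=0$. In all other cases the $D_i$ preserve the
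stated conditions on $\nu$.

We have $\mu=k$ if $t_0=1$, and $\mu=0$ otherwise. By \eqref{h},
$\ord h\ge k-1-2\mu$. The order of $f_1f_2$ is $k$, $-2k$ or $0$, according
as $t_0=0$, $t_0=1$ or $t_0\ne0,1$. Hence
\begin{equation}\label{taumu}
\tau=\ord h+2-\ord(f_1f_2)\ge1+\mu,\qquad e+1\le e'+\tau.
\end{equation}
Let $Q$ be a polynomial in the iterated derivatives of elements of
$\widehat W$, each monomial of which involves $D_2$ exactly $m$ times.
Suppose that all weights of $Q$ are at least $\beta e'$. The preceding
estimates give
\begin{equation}\label{estimate}
\ord(Qh^m)\ge\beta e'-m(1+\mu)\ge\beta e'-m\tau.
\end{equation}

Apply this to $Q=\det(D_1^j\bu,D_2^j\bu)_{1\le j\le K}$, with
$m=\binom{K+1}2$. We may take $\beta=\dim\ker\operatorname{tr}$, which is at
least $2K-4$. The element $v_1^j\wedge v_2^j$ has order $(2j-1)\tau$ in
$\det Q_j$, and $\ord D_1+\ord D_2=-\ord h-\tau$. Therefore
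$$R\ge\sum_{j\le K}\rho_j=\ord(Qh^m)+m\tau-K^2\tau\ge\beta e'-K^2\tau.$$
With \eqref{taumu}, this gives (2) unless $\operatorname{tr}$ is injective.

\smallskip
\emph{Step 7: the injective case.} Now $K=2$ and $\operatorname{tr}$ is
bijective. Choose $u_0,u_1,u_2,u_3\in\widehat W$ whose terms with $\beta<1$
are $\Phi$, $U_+$, $U_-$, $U_+U_-$. Write
$$du_i\wedge du_j=J_{ij}h=F^{-\eps}p_{ij}\Omega.$$
The rational functions $P_1=p_{02}/p_{01}$ and $P_2=p_{12}/p_{03}$ on
$\PP^2$ have lowest weight $0$. Their lowest terms are the following
algebraic functions of $t$:
$$\bar P_1=U_-/U_+,\qquad\bar P_2=-\frac12\,\frac{d\log\bar P_1}{d\Phi}.$$

Suppose that $P_1$ and $P_2$ are algebraically dependent. By L\"uroth's
theorem, $\CC(P_1,P_2)$ is then the function field of $\PP^1$. As $\bar P_1$
is not constant, the valuation is trivial on this field, so taking lowest
terms embeds it in the algebraic closure of $\CC(t)$. The embedding sends
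$dP_1/(P_1P_2)$ to the holomorphic differential $-2\,d\Phi$. This gives a
non-zero holomorphic differential on $\PP^1$, which is absurd. Hence
$$\Xi=p_{01}^2\,p_{03}^2\,dP_1\wedge dP_2/\Omega$$
is a non-zero element of $\mathcal S$.

We have $F^{-4\eps}\Xi\,\Omega^5=Qh^5$, where
$$Q=J_{01}^2J_{03}^2\,(D_1P_1\,D_2P_2-D_2P_1\,D_1P_2)$$
is a polynomial of the kind considered in \eqref{estimate}, with $m=5$. It
vanishes on $(\Phi,U_+,U_-,U_+U_-)$, because $\bar P_1$ and $\bar P_2$ depend
only on $t$. So all its weights are at least $e'$, and
$\ord\Xi\ge e'-5\tau$. With \eqref{taumu}, this gives (3).
\end{proof}

\subsection{End of the proofs}

\begin{proof}[Proof of Theorem \ref{main}]
Put $M=R+\binom K2\tau$, so that $\deg M<K\eps d$ by \eqref{budget}. Let $E$
be a curve which is not ordinary. Then $1\le R_2+2\tau$. So in case (1) of
Proposition~\ref{local}, \eqref{RR} gives
$$\re e+1\le\tau+2\le\frac{2R}{K-1}+5\tau.$$

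If $K=19$, cases (1) and (2) both give $\re e+1\le M/9$. Then
\eqref{residue} yields $d<\frac{19}9\eps d<d$, a contradiction. If $K=3$,
they both give $\re e+1\le2M$, and we get $d<6\eps d<d$.

Let $K=2$. Cases (1) and (2) give $\re e+1\le5M$. For each remaining curve
$E$, choose $\Xi_E$ as in (3). Since $\tau\ge1$,
$$\re e+1\le(\ord\Xi_E-104)+110M.$$
Restrict $\mathcal S$ to a general line. The Wronskian of a basis of the
restricted space has at most $105\cdot4\eps d$ zeros. At each point where the
line meets $E$, it vanishes to order at least $\ord\Xi_E-104$. Hence
$\sum_E(\ord\Xi_E-104)\deg E\le420\eps d$. Now \eqref{residue} gives
$$d\le420\eps d+110\deg M<640\eps d.$$
This is impossible, since $\eps\le4/N\le1/640$.

So $W_a+W_{N-a}$ is proportional, and the theorem follows from
\S\ref{reduction} and \S\ref{pencils}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{exist}]
Only $N=3,4,6$ remain, and we recall the known argument (cf.~\cite{CC,CL}).
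If $W_1$ and $W_{N-1}$ are both non-zero, their sum is proportional by
\eqref{wedge}. Otherwise $\mu_N$ acts by scalars on the tangent space of the
primitive factor of $\Alb(V)$. The lattice of this factor is a free
$\ZZ[\zeta]$-module, so the factor maps equivariantly onto
$\CC/\ZZ[\zeta]$. Basing the Albanese map at a fixed point, we get an
equivariant surjection of $V$ onto this elliptic curve. In both cases
\S\ref{pencils} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{irr}]
By Zariski's theorem \cite{Zar,Lib}, the order $N$ of the root is neither
$1$ nor a prime power. If $N\ne6,10$ and $r\ge39$, Theorem~\ref{main} gives a
pencil with irreducible general member and at least $41$ orbifold points.
Only one of the corresponding members contains $C$, so the others are
multiple curves. But such a pencil has at most two multiple members
\cite[\S2.2]{CL}.
\end{proof}

\section{Curves of depth three}\label{examples}

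The following curves show that the bound $4$ in Theorem~\ref{main} is the
best possible. They are the curves of \cite[Theorem 3.5]{ACL}, taken with an
even exponent in order to reach every $N$.

\begin{thm}\label{sharp}
Let $N\ge3$ and $m=2N$, and let $C$ be the curve
$$F=x_0^{2m}+x_1^{2m}+x_2^{2m}-2(x_0^mx_1^m+x_1^mx_2^m+x_2^mx_0^m)=0.$$
A character $\chi$ of order $N$ as in the Introduction has depth at least
$3$, and the image of $\alb_\chi$ is a surface. For $N\ge2560$ the depth is
exactly $3$.
\end{thm}

\begin{proof}
The curve is reduced, being the preimage of a smooth conic under the $m$-th
power map. For $\{i,j,k\}=\{0,1,2\}$ put $y_i=x_j^m+x_k^m-x_i^m$, so that
$F=y_i^2-4(x_jx_k)^m$. Consider the rational forms on $V$
$$\omega_i=\frac{F^{1/N}(x_jx_k)^{N-2}}{y_i}\;d\log\frac{(x_jx_k)^m}F.$$
Put $x=x_jx_k/F^{1/m}$ and $y=y_i/F^{1/2}$. On a finite cover of $V$, the
form $\omega_i$ is the pull-back of the holomorphic form $m\,x^{N-3}dx/y$ on
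the curve $y^2=1+4x^{2N}$. Hence $\omega_i\in W_1$.

On the line $x_i=0$, the forms $\omega_j$ and $\omega_k$ restrict to zero,
while $\omega_i$ does not. So the three forms are linearly independent. The
line $x_0=0$ lies in a fiber of $(x_0x_2)^m/F$ but not in a fiber of
$(x_1x_2)^m/F$. So these two functions are independent, and
$\omega_0\wedge\omega_1\ne0$. The last assertion follows from
Theorem~\ref{main}.
\end{proof}

\begin{remark}\label{limits}
The proof of Theorem~\ref{main} needs an integer $a$ prime to $N$ with
$N/3<a<N/2$. For $N\ge3$ there is one exactly when
$N\notin\{3,4,6,10\}$. For these four orders, \eqref{budget0} no longer leads
to an equation of order two. The assumption that $\chi$ has the same value
on all meridians enters in Case 4 of Proposition~\ref{structure}, where a
single constant $\alpha$ produces the cancellation along all components at
once.
\end{remark}

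\end{document}
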